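\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\pt}{{\rm pt}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title[Rationally connected symplectic manifolds]
{Rationally connected symplectic manifolds with arbitrary finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We blow up a projective bundle, equipped with a minimal coupling form, along a
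rational threefold, and obtain closed symplectic manifolds whose point class is
not nilpotent in quantum cohomology. Every finite group occurs as their
fundamental group, in every even dimension at least $14$. In particular a
rationally connected symplectic manifold need not be simply connected.
\end{abstract}

\maketitle

\section{Introduction and results}

Koll\'ar's conjecture \cite{Ko} that rational connectedness of projective
manifolds is invariant under symplectic deformation has led many authors to
study a symplectic version of this property (cf.\
\cite{BPX,LR,Ta,Ti,Vo,Des}). A closed connected symplectic manifold is called
\emph{rationally connected} if it has a nonzero genus zero Gromov--Witten
invariant $\langle\pt,\pt,\alpha_1,\dots,\alpha_r\rangle_A$ with two point
insertions. The first topological question about these manifolds is the following.

\begin{question}\label{q:1}
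Is every rationally connected symplectic manifold simply connected? If not,
which fundamental groups occur?
\end{question}

Rationally connected projective manifolds are simply connected, by Campana
\cite{Ca} and Koll\'ar, Miyaoka and Mori \cite{KMM}. The proof has two halves.
The rational curves force the fundamental group to be finite, and it is then
trivial because the manifold and its universal cover both have $\chi(\Oo)=1$.
Pieloch \cite{Pi} proved the symplectic counterpart of the first half: a
rationally connected symplectic manifold has finite fundamental group. Bounds for
the order of this group were obtained very recently in \cite{FOP}. In dimension
four the manifolds in question are rational surfaces (cf.\ \cite{LR}), and so are
simply connected. The twistor spaces studied by Fine and Panov \cite{FP} are
symplectic Fano manifolds which are not simply connected, but their fundamental
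groups are infinite, so they are not rationally connected. As far as we know, no
rationally connected symplectic manifold with nontrivial fundamental group has
been found before.

One might hope to recover simple connectivity from a stronger definition. A
manifold is called \emph{strongly rationally connected} if $\pt*\pt\ne0$ in small
quantum cohomology \cite[Problem 3]{Prob}. A rationally connected variety has
rational curves through any finite set of points, and it is natural to ask for
still more.

\begin{question}\label{q:2}
Suppose that all quantum powers of the point class of $(M,\omega)$ are nonzero.
Is $M$ simply connected?
\end{question}

We answer both questions in the negative. The method comes from Lu's work
\cite{Lu1} on the Hofer--Zehnder capacity near a symplectic submanifold. He put
the coupling form of Sternberg and Weinstein on a projective bundle over an
arbitrary symplectic base, and used a fibred almost complex structure to show that
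the lines in the fibres have a nonzero invariant with one point insertion. These
lines never join points of different fibres. We join them by blowing up a
rational threefold $W$ which meets the fibres with nonzero intersection number. A
general point is linked to the exceptional divisor by lines in its fibre. The
exceptional divisor is a second projective bundle, this time over $W$, and its
fibres are linked by lifts of lines in $W$.

Blowing up a submanifold supplied by Gromov's embedding theorems goes back to
McDuff \cite{Mc}. That the curves of the centre should be visible in the blow-up
is suggested by the work of Hu, Li and Ruan \cite{HLR} and by Iritani's
decomposition theorem for projective blow-ups \cite{Ir}. We use neither result,
since all invariants that we need are counts of regular spheres.

Write $K_Y$ for the canonical line bundle of a symplectic manifold $Y$, and
${\rm P}(V)$ for the bundle of lines in a complex vector bundle $V$. Here is our
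main result.

\begin{theorem}\label{th:main}
Let $(Y,\omega_Y)$ be a closed connected symplectic $6$-manifold with $\pi_1(Y)$
finite and $\pi_2(Y)\cong\Z$, and let $k\ge4$. Then $X={\rm P}(K_Y\oplus\C^k)$,
with a suitable symplectic form, contains a symplectic submanifold $W$,
diffeomorphic to the blow-up of $\CP^3$ along a curve, with the following
property. In the small quantum cohomology of a sufficiently small blow-up
$(M,\omega)$ of $X$ along $W$,
\begin{equation}\label{e:main}
\pt^{*s}\ne0\qquad\text{for all }s\ge1.
\end{equation}
Moreover $\dim M=2k+6$ and $\pi_1(M)\cong\pi_1(Y)$.
\end{theorem}

Together with Pieloch's theorem, which gives the implication
(ii)$\Rightarrow$(i) below, this determines the groups in Question~\ref{q:1}.

\begin{corollary}\label{cor:groups}
For a group $G$ and an integer $n\ge7$ the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is finite.
\item[(ii)] $G$ is the fundamental group of a rationally connected symplectic
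manifold of dimension $2n$.
\item[(iii)] $G$ is the fundamental group of a closed symplectic manifold of
dimension $2n$ satisfying \eqref{e:main}.
\end{itemize}
\end{corollary}

Invariants with two point insertions bound the Hofer--Zehnder capacity $c_{HZ}$,
and also its $\pi_1$-sensitive version $c^\circ_{HZ}$, which is defined using
contractible orbits only. Thus we also get the following.

\begin{corollary}\label{cor:HZ}
For every finite group $G$ and every $n\ge7$ there is a closed symplectic
$2n$-manifold with fundamental group $G$ and $c_{HZ}\le c^\circ_{HZ}<\infty$.
\end{corollary}

Section 2 collects what we need about minimal coupling, blow-ups and symplectic
embeddings. In Section 3 we construct the pair $(X,W)$, whose properties are
listed in Theorem~\ref{th:pair}. In Section 4 we state the required
Gromov--Witten invariants of $M$ as Theorem~\ref{th:GW}, deduce the results above,
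and then compute the invariants.

\section{Minimal coupling and blowing up}

Let $V\to S$ be a Hermitian vector bundle of rank $r$ with a unitary connection,
and let ${\rm U}(V)$ be its unitary frame bundle. Then
${\rm P}(V)={\rm U}(V)\times_{U(r)}\CP^{r-1}$. Denote its projection by $\Pp$ and
its tautological line bundle by $\Oo(-1)$. We normalize $\omega_{\rm FS}$ so that
a line has area $1$. The construction of Sternberg \cite{St} and Weinstein
\cite{We} gives the following (cf.\ \cite[Sections 2 and 3]{Lu1}).

\begin{theorem}\label{th:coupling}
There is a closed $2$-form $\tau_V$ on ${\rm P}(V)$, the Chern form of $\Oo(1)$
for the induced connection, with the following properties.
\begin{itemize}
\item[(i)] It restricts to $\omega_{\rm FS}$ on each fibre.
\item[(ii)] Over an open set on which $V$ and its connection are trivialized, it
is the pullback of $\omega_{\rm FS}$.
\item[(iii)] If $(S,\omega_S)$ is a closed symplectic manifold, then
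$\tau_V+T\Pp^*\omega_S$ is symplectic for all large $T$, with first Chern class
$r[\tau_V]+\Pp^*(c_1(S)+c_1(V))$.
\end{itemize}
\end{theorem}

Suppose that $S$ has an almost complex structure, and that $U(r)$ acts by
biholomorphisms on a complex manifold $Q$. The \emph{fibred} almost complex
structure on ${\rm U}(V)\times_{U(r)}Q$ is the sum of the horizontal lift of the
structure of $S$ and the structure of $Q$. The projection to $S$ is holomorphic,
and an equivariant holomorphic map of fibres induces a holomorphic map of bundles.
Over an embedded holomorphic curve $\ell\subset S$ the connection makes
$V|_\ell$ a holomorphic bundle, and the fibred structure on ${\rm P}(V)|_\ell$ is
the complex structure of its projectivization.

Now let $W$ be a closed symplectic submanifold of codimension $2k\ge4$ in a closed
symplectic manifold $(X,\Omega)$, and let $J_W$ be a tame almost complex structure
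on $W$. Give the symplectic normal bundle $N$ a compatible Hermitian structure and
a unitary connection. Identify a disc bundle in $N$ with a neighborhood of $W$ by
a map whose derivative along $W$ is the identity. The fibred structure of $N$ is
tamed by $\Omega$ along $W$, hence near $W$. We call an $\Omega$-tame structure
$J_X$ on $X$ \emph{adapted} if it agrees with this fibred structure near $W$.

Replacing each fibre of the disc bundle by its complex blow-up at the origin, we
obtain a closed manifold $M$ and a map $\pi:M\to X$. The exceptional divisor is
$E={\rm P}(N)$, with normal bundle $\Oo(-1)$. We also write $E$ for its Poincar\'e
dual. An adapted $J_X$ lifts to an almost complex structure $J_0$ on $M$, which is
fibred near $E$ and makes $\pi$ holomorphic.

\begin{lemma}\label{lem:blowup}
For all small $\varepsilon>0$ there is a symplectic form $\omega$ on $M$, in the
class $\pi^*[\Omega]-\varepsilon E$, which tames $J_0$. One has
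\begin{equation}\label{e:blowup}
\pi_1(M)\cong\pi_1(X),\qquad c_1(M)=\pi^*c_1(X)-(k-1)E.
\end{equation}
\end{lemma}

\begin{proof}
The class $-E$ restricts to $[\tau_N]$ on $E$, so it has a closed representative
$\eta$ which restricts to $\tau_N$. For a unit vector $\zeta\in TM$ we have
$\pi^*\Omega(\zeta,J_0\zeta)\ge0$, with equality only if $\zeta$ is tangent to a
fibre of $E\to W$. In that case $\eta(\zeta,J_0\zeta)>0$. By compactness
$\omega=\pi^*\Omega+\varepsilon\eta$ tames $J_0$ for small $\varepsilon>0$. The
formulas \eqref{e:blowup} are standard (cf.\ \cite{Mc}).
\end{proof}

We call $(M,\omega)$ a \emph{small blow-up} of $X$ along $W$. The centre $W$ will
be produced by the following case of Gromov's $h$-principle.

\begin{theorem}\label{th:h}
Let $(W,\omega_W)$ be a closed symplectic $6$-manifold, $(X,\Omega)$ a symplectic
manifold of dimension $2k+6\ge14$, and $\Delta\subset W$ a finite union of
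disjoint closed balls. Let $F_0:W\to X$ be a smooth map with
$F_0^*[\Omega]=[\omega_W]$ which is a symplectic embedding near $\Delta$. Then
there are embeddings $F:W\to X$, arbitrarily $C^0$-close to $F_0$, with
$F^*\Omega=\omega_W$ and $F=F_0$ on $\Delta$.
\end{theorem}

Indeed, by general position we may assume that $F_0$ is an embedding. The space of
linear symplectic embeddings $\R^6\to\R^{2k+6}$ is $2k$-connected, and the space
of all linear embeddings is $(2k-1)$-connected. So $dF_0$ is homotopic, through
injective bundle maps and relative to a neighborhood of $\Delta$, to a symplectic
bundle map. Also $H^2(W,\Delta;\R)=H^2(W;\R)$. These are the hypotheses of the
relative, $C^0$-dense $h$-principle for symplectic embeddings of codimension at
least four, see \cite[Section 3.4.2]{Gr} and \cite[Section 12.1]{EM}.

\section{A rational threefold in a projective bundle}

From now on $Y$ and $k$ are as in Theorem~\ref{th:main}. Let $\widetilde Y$ be the
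universal cover of $Y$, a closed manifold, and put $b_3(\widetilde Y)=2g$. Choose
a smooth connected curve $C\subset\CP^3$ of genus $g'\ge g$. Let $(W,J_W)$ be the
complex blow-up of $\CP^3$ along $C$, and let $h\in H^2(W;\Z)$ be the pullback of
the hyperplane class. The manifold $W$ is projective and simply connected, and
$b_3(W)=2g'$.

\begin{lemma}\label{lem:f}
There is a smooth map $f:W\to Y$ such that $f^*[\omega_Y]$ is a K\"ahler class.
In particular $m:=\deg f$ is positive.
\end{lemma}

\begin{proof}
We have $H_2(\widetilde Y;\Z)\cong\Z$. Let $v$ be the generator of
$H^2(\widetilde Y;\Z)$ of which the pullback of $[\omega_Y]$ is a positive
multiple. Then $v^3\ne0$. Fix an ample class $w\in H^2(W;\Z)$. It suffices to
find a continuous map $W\to\widetilde Y$ which pulls $v$ back to a positive
multiple of $w$. By Wall's splitting theorem \cite[Theorem 1]{Wa},
\[
\widetilde Y\cong Y_0\,\#\,g(S^3\times S^3),\qquad
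W\cong W_0\,\#\,g'(S^3\times S^3),
\]
where $Y_0$ and $W_0$ are closed, simply connected and have $b_3=0$. We regard
$v$ and $w$ as classes on $Y_0$ and $W_0$.

The map $Y_0\to\CP^3$ which classifies $v$ is an isomorphism on rational
cohomology. Hence $\pi_3(Y_0)$ and $\pi_5(Y_0)$ are finite. Start with a map
$\CP^1\to Y_0$ on which $v$ is positive. For $j=1,2$, the obstruction to
extending a map from $\CP^j$ to $\CP^{j+1}$ lies in $\pi_{2j+1}(Y_0)$.
Precomposition with $[z_i]\mapsto[z_i^r]$ multiplies it by $r^{j+1}$, and so kills
it for a suitable $r\ge1$. We obtain a map $\CP^3\to Y_0$ which is positive on
$v$. Composing it with the map $W_0\to\CP^3$ which classifies $w$, we get
$f_0:W_0\to Y_0$ with $f_0^*v$ a positive multiple of $w$.

Let $W_0^\circ$ and $Y_0^\circ$ be the complements of open balls, and let
$\sigma_W\in\pi_5(W_0^\circ)$ and $\sigma_Y\in\pi_5(Y_0^\circ)$ be the classes of
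their boundary spheres. The pair $(Y_0,Y_0^\circ)$ is $5$-connected, and
$W_0^\circ$ has the homotopy type of a complex of dimension at most $5$. So we may
assume that $f_0(W_0^\circ)\subset Y_0^\circ$. Since $\pi_6(Y_0,Y_0^\circ)\cong\Z$
is generated by the removed ball, $f_{0*}\sigma_W=\mu\sigma_Y$ for some
$\mu\in\Z$.

Up to homotopy, $\widetilde Y$ is obtained from the wedge of $Y_0^\circ$ and
three-spheres $a_i,b_i$, $1\le i\le g$, by attaching a $6$-cell along
$\sigma_Y+\sum[a_i,b_i]$, where the brackets are Whitehead products. Similarly
$W$ is obtained from $W_0^\circ$ and three-spheres $a'_i,b'_i$, $1\le i\le g'$, by
attaching a cell along $\sigma_W+\sum[a'_i,b'_i]$. Map the second wedge to the
first by $f_0$ on $W_0^\circ$, by $a_i'\mapsto\mu a_i$ and $b_i'\mapsto b_i$ for
$i\le g$, and by the constant map on the other spheres. The attaching class of
$W$ goes to $\mu(\sigma_Y+\sum[a_i,b_i])$, which vanishes in
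$\pi_5(\widetilde Y)$. So the map extends over $W$, and it has the required effect
on $H^2$. Finally $m\int_Y\omega_Y^3=\int_Wf^*[\omega_Y]^3>0$.
\end{proof}

Put $V=K_Y\oplus\C^k$ and $X={\rm P}(V)$. Let $x=c_1(\Oo(1))\in H^2(X;\Z)$, and
let $\lambda$ be the class of a line in a fibre of $\Pp:X\to Y$.

\begin{theorem}\label{th:pair}
There exist a symplectic form $\Omega=\tau_V+T\Pp^*\omega_Y$, an embedding of $W$
in $X$ as a symplectic submanifold on which $\Omega$ tames $J_W$, and an adapted
structure $J_X$ extending $J_W$, such that the following hold.
\begin{itemize}
\item[($1^\circ$)] $c_1(X)=(k+1)x$, $x|_W=h$ and $\Omega(\lambda)=1$.
\item[($2^\circ$)] For some line $\ell\subset\CP^3\setminus C\subset W$ there is
an isomorphism of holomorphic bundles
$N|_\ell\cong\Oo(1)^{\oplus(k-3)}\oplus\Oo^{\oplus3}$.
\item[($3^\circ$)] There is a closed Darboux ball $B\subset Y$, of radius $R$ with
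$T\pi R^2>1$, over which $(X,\Omega,J_X)$ is the K\"ahler product
$(B\times\CP^k,\,T\omega_{\rm std}\oplus\omega_{\rm FS})$, and
\[
W\cap\Pp^{-1}(B)=B\times\{p_1,\dots,p_m\}
\]
for distinct points $p_1,\dots,p_m\in\CP^k$.
\end{itemize}
\end{theorem}

\begin{proof}
By Hopf's theorem on the degree (see \cite{Ep}) we may deform $f$ so that some
regular value $y$ has exactly $m$ preimages $w_1,\dots,w_m$, at each of which $f$
preserves orientation. Take a K\"ahler form in the class $f^*[\omega_Y]$, and
holomorphic coordinates centred at each $w_i$ in which it is standard at the
origin. Its difference from the standard form has a primitive vanishing to second
order. Cutting off this primitive in a small ball, we get a cohomologous form
$\beta$ which tames $J_W$ and is standard near each $w_i$. Choose a Darboux chart
centred at $y$. After precomposing $f$ with a diffeomorphism isotopic to the
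identity and fixing the $w_i$, we may assume that in these coordinates $f$ is the
identity near each $w_i$.

Choose a line $\ell\subset\CP^3\setminus C$ which misses the $w_i$. For a small
closed ball $D$ centred at $y$, the set $f^{-1}(D)$ is a disjoint union of balls
$D_1,\dots,D_m$ which miss $\ell$, and near each $D_i$ the map $f$ is holomorphic
and pulls $\omega_Y$ back to $\beta$. Let $B$ be the concentric ball of half the
radius, and call its radius $R$.

Give $V$ a unitary connection which is trivialized near $D$. Let $\theta$ be a
closed form in the class $h$ which vanishes near the $D_i$. Now fix $T$ so large
that $T\pi R^2>1$, that $\Omega$ is symplectic, and that
$\omega_W=\theta+T\beta$ tames $J_W$.

Let ${\mathcal H}\to W$ be the line bundle with first Chern class $h$, trivialized
near the $D_i$, and pick distinct points $p_i\in\CP^k$. The bundle
${\mathcal H}\otimes f^*V$ has real rank $2k+2>6$. So it has a nowhere zero
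section which near each $D_i$ is a constant vector spanning $p_i$. This section
embeds ${\mathcal H}^{-1}$ in $f^*V$, and so defines a lift $F_0:W\to X$ of $f$
with $F_0^*x=h$. Hence $F_0^*[\Omega]=[\omega_W]$. By
Theorem~\ref{th:coupling}(ii), $F_0$ is a symplectic embedding near
$\Delta=\bigcup D_i$, with $F_0(D_i)=D\times\{p_i\}$.

Theorem~\ref{th:h} gives a symplectic embedding $F$ which equals $F_0$ on
$\Delta$, and is so close to $F_0$ that $\Pp(F(W\setminus\Delta))$ misses a
neighborhood of $B$. We identify $W$ with its image. Since $c_1(V)=-c_1(Y)$,
property ($1^\circ$) follows from Theorem~\ref{th:coupling}.

Over a neighborhood of $B$, give $N$ the Hermitian structure of $T_{p_i}\CP^k$ and
the trivial connection, and define the tubular neighborhood by holomorphic charts
of $\CP^k$ at the $p_i$. Extend the Hermitian structure and the tubular
neighborhood over $W$. The bundle $N|_\ell$ has rank $k$ and degree
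$c_1(X)(\ell)-c_1(W)(\ell)=(k+1)-4$. It is therefore smoothly isomorphic to
$\Oo(1)^{\oplus(k-3)}\oplus\Oo^{\oplus3}$. We extend the connection over $W$ so
that on $\ell$ it is the Chern connection of this holomorphic bundle. This gives
($2^\circ$). The fibred structure near $W$ and the product structure near
$\Pp^{-1}(B)$ are tame, and agree where both are defined. As the space of tame
structures on a symplectic vector space is contractible, they extend to a tame
$J_X$ after shrinking the neighborhoods. This gives ($3^\circ$).
\end{proof}

\section{Proof of the main result}

We first recall the facts about genus zero Gromov--Witten invariants with rational
coefficients that will be used (see \cite{FO,LT}, and \cite{Hi,HS} for a recent
treatment). The invariants $\langle\alpha_1,\dots,\alpha_r\rangle_A$ of a closed
symplectic manifold may be computed with any tame $J$, and satisfy the dimension,
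divisor and splitting axioms. Suppose that the $\alpha_i$ are dual to closed
oriented submanifolds $Z_i$. Suppose also that every stable map of class $A$
sending the $i$th marked point to $Z_i$, for all $i$, is a simple regular sphere
at which the evaluation map is transverse to $\prod Z_i$. Then the invariant is
the signed number of these maps. In particular it is zero if there are none.

Let $\Lambda$ be the ring of series $\sum r_Aq^A$, with $r_A\in\Q$ and
$A\in H_2(M;\Z)/{\rm torsion}$, which have finitely many terms below each value of
$\omega(A)$. It is an integral domain. On $QH=H^{\rm ev}(M;\Q)\otimes\Lambda$,
with the Poincar\'e pairing $(\cdot,\cdot)$, the formula
\[
(\alpha_1*\alpha_2,\alpha_3)=\sum_A\langle\alpha_1,\alpha_2,\alpha_3\rangle_A\,q^A
\]
defines the small quantum product, which is commutative and associative. In this
section a class in $H^{2i}$ is said to have \emph{degree} $i$.

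Let $(M,\omega)$ be a small blow-up of the pair $(X,W)$ of
Theorem~\ref{th:pair}. Its point class has degree $k+3$. Classes
$\gamma\in H_2(M;\Q)$ are identified with their Poincar\'e duals, of degree $k+2$.
We write $x$ for $\pi^*x$ and put
\[
\xi=-E,\qquad a=x\,\xi^{k-2},\qquad d(A)=\langle x,A\rangle,
\]
where powers are cup powers. By \eqref{e:blowup} and ($1^\circ$),
\begin{equation}\label{e:c1}
c_1(A)=(k+1)\,d(A)-(k-1)\,E\cdot A .
\end{equation}
Denote by $E_z\cong\CP^{k-1}$ the fibre of $E$ over $z\in W$, and put
$P=E|_\ell={\rm P}(N|_\ell)$. Let $e$ be the class of a line in $E_z$, and let
$\lambda$ now denote the class of a fibre line of $X$ missing $W$. Classes in
$H_2(P;\Z)$ are determined by their pairings with $x$ and $E$, so we may define
$A_\ell\in H_2(P;\Z)$ by the last column of the table
\[
\begin{array}{c|ccc}
A& e&\lambda-e&A_\ell\\ \hline
d(A)&0&1&1\\
E\cdot A&-1&1&-1
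\end{array}
\]

\begin{theorem}\label{th:GW}
Let $\gamma,\gamma'\in H_2(M;\Q)$, and let $\alpha,\alpha'$ be homogeneous even
cohomology classes.
\begin{itemize}
\item[(i)] $\langle\pt,E,E\rangle_{\lambda-e}=m$.
\item[(ii)] If $d(A)<0$, all invariants in the class $A$ vanish.
\item[(iii)] Let $d(A)=0$. Then $\langle\pt,E,\alpha\rangle_A=0$, and
$\langle\gamma,\alpha,\alpha'\rangle_A=0$ whenever $\alpha=a$ or
$\deg\alpha\ge k$. Moreover $\langle\gamma,\xi^{k-2},\xi^2\rangle_A$ equals
$E\cdot\gamma$ if $A=e$, and is zero otherwise.
\item[(iv)] Let $d(A)=1$. Then $\langle\pt,\alpha,\pt\rangle_A=0$. Moreover
$\langle\gamma,a,\gamma'\rangle_A$ equals $(E\cdot\gamma)(E\cdot\gamma')$ if
$A=A_\ell$, and is zero otherwise.
\end{itemize}
\end{theorem}

This theorem is proved after its applications.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By \eqref{e:blowup}, $\pi_1(M)\cong\pi_1(X)\cong\pi_1(Y)$. It remains to prove
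\eqref{e:main}.

By Theorem~\ref{th:GW}(ii) we can write $*=\sum_{j\ge0}*_j$, where $*_j$ collects
the classes $A$ with $d(A)=j$. For $u\in QH$ let $u_j$ be the sum of the terms of
$u$ whose exponent $A$ has $d(A)=j$. If $u$ and $u'$ have no terms with $j<0$,
then
\begin{equation}\label{e:expand}
(u*u')_j=\sum_{j_1+j_2+j_3=j}u_{j_1}*_{j_2}u'_{j_3}.
\end{equation}
In particular $*_0$ is itself commutative and associative.

Say that $u$ has \emph{type} $i\in\Z/(k-1)$ if it is a $\Lambda$-linear
combination of classes of degree congruent to $i$. By \eqref{e:c1},
$c_1(A)\equiv2d(A)$ modulo $k-1$. Hence the $*_j$-product of elements of types $i$
and $i'$ has type $i+i'-2j$. The classes $\pt$, $E$ and $a$ have types $4$, $1$
and $0$.

{\bf Step 1.} {\it A quotient of $(QH,*_0)$ in which $E$ is not nilpotent.} Put
$I=H_2(M;\Q)\otimes\Lambda\subset QH$, and let ${\mathcal R}$ be the quotient of
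$(QH,*_0)$ by the ideal $\{u\mid u*_0I=0\}$. It has no $\Lambda$-torsion, because
$QH$ has none. The image of $E$ is nonzero, because
$(E*_0\gamma,1)=E\cdot\gamma$. By Theorem~\ref{th:GW}(iii), the class $a$ and all
classes of degree at least $k$ vanish in ${\mathcal R}$. An element of type $1$
has components only in degrees $1,k,2k-1,\dots$, so it is equal in ${\mathcal R}$
to its component of degree $1$. By Poincar\'e duality we conclude:
\begin{equation}\label{e:test}
\parbox{0.78\textwidth}{if $u$ has type $1$, $c\in\Lambda$, and
$(u,\gamma)=c\,(E\cdot\gamma)$ for all $\gamma\in H_2(M;\Q)$, then $u=cE$ in
${\mathcal R}$.}
\end{equation}

For $d(A)=0$ and $A\ne0$, the coefficient of $q^A$ in $E*_0E$ has degree
$2+(k-1)E\cdot A$. This is negative if $E\cdot A<0$, and exceeds $k$ if
$E\cdot A>0$. If $E\cdot A=0$, the coefficient is zero by the divisor axiom. Hence
$E*_0E=\xi^2$ in ${\mathcal R}$. Applying \eqref{e:test} and
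Theorem~\ref{th:GW}(iii) to $\xi^{k-2}*_0\xi^2$, we get
\[
\xi^{k-2}*_0E*_0E=q^eE\quad\text{in }{\mathcal R}.
\]
If the $s$th power of $E$ vanished in ${\mathcal R}$ for some $s\ge2$, so would
the $(s-1)$st. Therefore $E$ is not nilpotent in ${\mathcal R}$.

{\bf Step 2.} {\it The leading term of $\pt*E*a$.} Put $v=\pt*E$. By
Theorem~\ref{th:GW}(iii), $v_0=0$. For $d(A)=1$ the coefficient of $q^A$ in $v$
has degree $3+(k-1)E\cdot A$. If $E\cdot A\ge2$, this exceeds $k+3$. If
$E\cdot A=0$, the coefficient is zero by the divisor axiom. If $E\cdot A<0$, the
degree is negative unless $k=4$ and $E\cdot A=-1$, and then the coefficient is
$\langle\pt,E,\pt\rangle_A=0$ by Theorem~\ref{th:GW}(iv). Only $E\cdot A=1$
remains, and so $v_1\in I$.

Since $a*_0I=0$, formula \eqref{e:expand} shows that $\Theta=v*a$ has
$\Theta_0=\Theta_1=0$ and
\[
\Theta_2=v_1*_1a+v_2*_0a .
\]
This element has type $4+1+0-4=1$. For $\gamma\in H_2(M;\Q)$ we have
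$(v_2*_0a,\gamma)=(v_2,a*_0\gamma)=0$. So Theorem~\ref{th:GW}(iv) gives
\[
(\Theta_2,\gamma)=c\,(E\cdot\gamma),\qquad
c=q^{A_\ell}(v_1,E)=q^{A_\ell}\sum_{d(A)=1}\langle\pt,E,E\rangle_A\,q^A .
\]
By Theorem~\ref{th:GW}(i) and Lemma~\ref{lem:f}, $c\ne0$. By \eqref{e:test},
$\Theta_2=cE$ in ${\mathcal R}$, so $\Theta_2$ is not nilpotent for $*_0$. By
\eqref{e:expand}, $(\Theta^{*s})_{2s}$ is the $s$th $*_0$-power of $\Theta_2$.
Hence $\pt^{*s}*(E*a)^{*s}=\Theta^{*s}\ne0$ for every $s$, which proves
\eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:groups} and \ref{cor:HZ}]
Let $G$ be finite. By Serre \cite[Proposition 15]{Se}, $G$ acts freely and
holomorphically on some smooth complete intersection threefold $\widetilde Y$. The
Lefschetz hyperplane theorem gives $\pi_1(\widetilde Y)=1$ and
$\pi_2(\widetilde Y)\cong\Z$. Applying Theorem~\ref{th:main} to the projective
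manifold $Y=\widetilde Y/G$, with $k=n-3$, we get (i)$\Rightarrow$(iii). If
$\pt*\pt\ne0$, then $\langle\pt,\pt,\alpha\rangle_A\ne0$ for some $A$ and
$\alpha$, so (iii)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(i) is the
theorem of \cite{Pi}. Finally, by \cite[Lemma 1.4 and Theorem 1.10]{Lu2}, a
nonzero invariant $\langle\pt,\pt,\alpha\rangle_A$ of a closed manifold implies
$c_{HZ}\le c_{HZ}^\circ\le\omega(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:GW}]
{\bf Step 1.} {\it Proof of} (i). We use the structure $J_0$. By ($3^\circ$), the
part of $M$ over $B$ is the complex manifold $B\times Q$, where $Q$ is the blow-up
of $\CP^k$ at $p_1,\dots,p_m$. Let $y$ be the centre of $B$. Choose $p\in\CP^k$
different from the $p_i$ and not on a line through two of them.

Consider a stable map $u$ of class $\lambda-e$ through $(y,p)$. The curve
$\pi\circ u$ has $\Omega$-area $1$. Suppose that a component of $u$ meets
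$\{y\}\times Q$ and is not contained in it. Its part over the interior of $B$ then
projects to a nonconstant proper holomorphic curve through the centre of $B$. By
the monotonicity inequality, $\pi\circ u$ has area at least $T\pi R^2>1$, a
contradiction. As the domain is connected, $u$ lies in $\{y\}\times Q$.

Its image in $\CP^k$ is a line through $p$, which contains at most one $p_i$. All
other nonconstant components lie in exceptional fibres, and have negative
intersection number with $E$. Since $E\cdot(\lambda-e)=1$, the map $u$ is the
proper transform of one of the $m$ lines $\overline{pp_i}$. For each of them
$u^*TM\cong\Oo(2)\oplus\Oo^{\oplus(k+2)}$, and $J_0$ is integrable nearby. So each
is regular, the evaluation map is a submersion there, and the sign is positive.
Thus $\langle\pt\rangle_{\lambda-e}=m$, and the divisor axiom gives (i).

{\bf Step 2.} {\it Choice of cycles.} Take coordinates $[z_0:z_1]$ on $\ell$, and
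three distinct points $0,1,\infty\in\ell$. By ($2^\circ$),
\[
N|_\ell\otimes\Oo(1)=\Oo(2)^{\oplus(k-3)}\oplus\Oo(1)^{\oplus3}.
\]
Denote by $U$ its space of holomorphic sections, which has dimension $3k-3$. The
section $s_0=(0,\dots,0;z_0,z_1,0)$ has no zeros. It defines a subbundle
$\Oo(-1)\subset N|_\ell$, that is, a holomorphic section $u_0:\ell\to P$ of class
$A_\ell$. Put $\nu_0=u_0(0)$ and $\nu_\infty=u_0(\infty)$. Let $\Gamma\subset E_1$
be the projective line spanned by $s_0(1)$ and the last summand. Regarding these
as linear subspaces of the fibres, we have
\begin{equation}\label{e:linear}
\{s\in U\mid s(0)\in\nu_0,\ s(1)\in\Gamma,\ s(\infty)\in\nu_\infty\}=\C s_0 .
\end{equation}
Indeed, the first $k-3$ components of such an $s$ are quadratic forms with three
zeros, and the last is a linear form with two zeros. The remaining two define an
endomorphism of $\C^2$ which preserves three lines, and so is a scalar. There are
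$(k-1)+(k-2)+(k-1)=3k-4$ linear conditions in \eqref{e:linear}. They are therefore
independent.

The class $a$ is the Euler class of a sum of $k-1$ line bundles, the first with
Chern class $x$ and the others with Chern class $\xi$. Over $P$ choose a section
of the first which is pulled back from a holomorphic section of $\Oo_\ell(1)$
vanishing at $1$. Choose smooth sections of the others which restrict on $E_1$ to
linear equations of $\Gamma$. The resulting section is transverse to zero on $P$,
and extends to a transverse section on $M$. Its zero set $Z$ is dual to $a$, and
meets $P$ transversally along $\Gamma$. In particular $Z\cap E_0=\emptyset$.

The integral classes $\gamma$ with $E\cdot\gamma=1$ span $H_2(M;\Q)$, because $-e$
is one of them. So we may assume that $\gamma$ and $\gamma'$ are of this kind.
Represent them by disjoint embedded closed oriented surfaces $L$ and $L'$
transverse to $E$. As $E$ is connected, pairs of intersection points of opposite
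signs can be removed by adding tubes, and the remaining point can be moved
anywhere in $E$. Thus we may assume that $L\cap E=\{\nu_0\}$ and
$L'\cap E=\{\nu_\infty\}$, both with positive sign.

{\bf Step 3.} {\it Locating the curves.} Consider the $\omega$-tame structures $J$
which agree with $J_0$ on $TM|_E$. A simple $J$-sphere not contained in $E$ has
injective points outside $E$, where $J$ may be perturbed freely. So we can choose
$J$ such that all these spheres are regular, and such that their evaluation maps
at one or two distinct points are transverse to $L$, $L'$, $E_0$, $E_\infty$, $P$
and to products of these (see \cite[Sections 3.2 and 3.4]{MS} and
\cite[Section 5]{CM}). For such a sphere, of class $A$, positivity of
intersections \cite[Section 7]{CM} says that $E\cdot A$ is at least the number of
points mapped to $E$. By \eqref{e:c1}, these spheres form, modulo
reparametrization, a manifold of real dimension $2\iota(A)$, where
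\begin{equation}\label{e:index}
\iota(A)=k+(k+1)\,d(A)-(k-1)\,E\cdot A .
\end{equation}
The condition of meeting $L$ or $L'$ lowers $\iota$ by $k+1$. Meeting $E_0$ or
$E_\infty$ lowers it by $3$, and meeting $P$ lowers it by $2$.

A sphere in $E$ projects to a holomorphic sphere in $W$, and $d$ is the degree of
its further projection to $\CP^3$. For a simple sphere not in $E$, $d<0$ would
give $\iota<0$. So all $J$-spheres have $d\ge0$. This proves (ii).

\begin{claim}\label{cl}
Let $u$ be a nonconstant genus zero stable $J$-map of class $A$.
\begin{itemize}
\item[(a)] If $d(A)=0$ and $u$ meets $L\cup L'\cup P$, then $u$ lies in a fibre
$E_z$ with $z\in\ell$.
\item[(b)] If $d(A)=1$ and $u$ meets both $L$ and $L'$, then $u$ lies in $P$.
\end{itemize}
\end{claim}

To prove (a), consider first a simple sphere with $d=0$ which is not contained in
$E$. It has $\iota\le k$, so it misses $L$ and $L'$. If it meets $E$, then
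$\iota\le1$, so it misses $P$. Hence a nonconstant sphere with $d=0$ which meets
$L\cup L'\cup P$ is contained in $E$, and therefore meets $P$. Its projection to
$\CP^3$ is constant, and so is a point $z\in\ell$. Since $\ell$ misses $C$, the
sphere lies in $E_z$. Assertion (a) follows by connectedness.

In (b) exactly one component $u_1$ has $d=1$, and it is simple. All others have
$d=0$. Applying (a) to the trees attached to $u_1$, we see that $u_1$ meets both
of the disjoint sets $L\cup E_0$ and $L'\cup E_\infty$. Suppose that $u_1$ is not
contained in $E$. Choose a point of $u_1$ in each set, and let $i\in\{0,1,2\}$ be
the number of these two points which lie in $E$. By \eqref{e:index},
\[
\iota\le2k+1-i(k-1)<2k+2-i(k-2)=3i+(2-i)(k+1).
\]
The right side is the number of conditions imposed on $u_1$, which is a
contradiction. So $u_1$ lies in $E$ and meets $E_0$ and $E_\infty$. Its projection
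to $\CP^3$ is a line through two points of $\ell$, so $u_1$ lies in $P$. By (a),
so do the other components. This proves Claim~\ref{cl}.

{\bf Step 4.} {\it Proof of} (iii). For $A=0$ all the assertions hold for reasons
of degree, so let $A\ne0$. By Claim~\ref{cl}(a), a stable map of class $A$ which
meets $L$ lies in $E_0$. Placing the point constraint on $L\setminus E$, we get
$\langle\pt,E,\alpha\rangle_A=0$. The fibre $E_0$ has real dimension $2k-2$. It is
missed by $Z$, and by a generic submanifold of codimension at least $2k$. Rational
cohomology is spanned by duals of submanifolds, so
$\langle\gamma,\alpha,\alpha'\rangle_A=0$ if $\alpha=a$ or $\deg\alpha\ge k$.

If $\langle\gamma,\xi^{k-2},\xi^2\rangle_A\ne0$, then $A$ is a multiple of $e$,
and the dimension axiom gives $c_1(A)=k-1$, so that $A=e$. As in Step 2, represent
$\xi^{k-2}$ and $\xi^2$ by submanifolds which meet $E_0\cong\CP^{k-1}$
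transversally in a general line and a general linear subspace of complex
codimension two. Exactly one line through $\nu_0$ meets both.

We check that it contributes $+1$. Along this line $TM$ is filtered by the tangent
bundle of the fibre and by $TE$. The linearized Cauchy--Riemann operator preserves
this filtration. The successive quotients are
$\Oo(2)\oplus\Oo(1)^{\oplus(k-2)}$ and $\Oo^{\oplus3}$, with their standard
operators, and a line bundle of degree $-1$. Every real Cauchy--Riemann operator
on the last bundle is bijective \cite[Appendix C]{MS}, and so is joined to a
complex linear one through bijective operators. Hence the line is regular, and its
infinitesimal deformations are tangent to $E$. As $L$ is positively transverse to
$E$, the constraint $L$ makes them vanish at the first marked point. This removes
the summand $\Oo^{\oplus3}$, and leaves a transverse complex intersection problem
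in $\CP^{k-1}$. So the contribution is $+1$.

{\bf Step 5.} {\it Proof of} (iv). Placing the two point constraints on
$L\setminus E$ and $L'\setminus E$, we get $\langle\pt,\alpha,\pt\rangle_A=0$ from
Claim~\ref{cl}(b). If $\langle\gamma,a,\gamma'\rangle_A\ne0$, the same claim shows
that $A$ comes from $H_2(P;\Z)$. The dimension axiom gives $c_1(A)=2k$. Hence
$E\cdot A=-1$ and $A=A_\ell$.

Let $u$ be a stable map of class $A_\ell$ which sends its three marked points to
$L$, $Z$ and $L'$. It lies in $P$, so it sends them to $\nu_0$, $\Gamma$ and
$\nu_\infty$. It consists of a holomorphic section of $P\to\ell$, given by a
subbundle $\Oo(b)\subset N|_\ell$, together with trees in fibres. Since
$E\cdot A_\ell=-1$, these trees have total degree $b+1\ge0$. Compose the inclusion
of $\Oo(b)$ with a map $\Oo(-1)\to\Oo(b)$ which vanishes at the base point of each
tree, to the order given by its degree. We obtain a nonzero $s\in U$.

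At each of the points $0,1,\infty$, either the section satisfies the constraint,
or there is a nonconstant tree and $s$ vanishes. So $s$ belongs to the space
\eqref{e:linear}, and is a multiple of $s_0$. As $s_0$ has no zeros, there are no
nonconstant trees. There are no constant components either, because the marked
points lie over distinct points of $\ell$. Thus $u=u_0$, with marked points
$0,1,\infty$.

It remains to check that $u_0$ contributes $+1$. We use the filtration of Step 4.
The quotients are now
\[
\bigl(N|_\ell\otimes\Oo(1)\bigr)/\Oo s_0,\qquad
TW|_\ell=\Oo(2)\oplus\Oo(1)^{\oplus2},
\]
with their standard operators, and a line bundle of degree $-1$. The first two
have $H^1=0$, and the operator on the third is bijective. So $u_0$ is regular, and
the kernel of its linearized operator is an extension of $H^0(TW|_\ell)$ by
$U/\C s_0$, with the complex orientation.

The linearized constraints are triangular with respect to this extension. On
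$H^0(TW|_\ell)$ they require vanishing at $0$ and $\infty$. This leaves the vector
fields tangent to $\ell$ with these two zeros, a complex line. The first equation
of $Z$ requires vanishing at $1$ as well, and maps this line isomorphically to
$\C$. On $U/\C s_0$ the remaining constraints are the $3k-4$ independent
conditions of \eqref{e:linear}. All these blocks are complex linear isomorphisms.
Hence the evaluation map is transverse to $L\times Z\times L'$ at $u_0$, with
positive sign, and $\langle\gamma,a,\gamma'\rangle_{A_\ell}=1$.
\end{proof}

\begin{remark}
When $Y$ is projective and $\pi_1(Y)\ne1$, both $X$ and $W$ are projective, but
the map $f$ of Lemma~\ref{lem:f} is not homotopic to a holomorphic map. Otherwise
$Y$ would be rationally connected, and hence simply connected. This is the point
at which the construction leaves algebraic geometry. The condition $k\ge4$ is
used to embed $W$ by general position, and in the degree counts above. We do not
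know the answer to Question~\ref{q:1} in dimensions $6$, $8$, $10$ and $12$.
\end{remark}

\end{document}
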